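\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\coker}{coker}
\def\R{\mathscr R}
\def\D{\mathscr D}
\def\B{\mathscr B}
\def\OO{\mathcal O}
\def\PP{\mathbf P^1}
\def\qp{\mathbf Q_p}
\def\g{\mathfrak g}
\def\wot{\mathbin{\widehat\otimes}}
\def\mat#1#2#3#4{\big(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\big)}

\begin{document}
\title[Families of $(\varphi,\Gamma)$-modules and $\GL_2(F)$]{An equivalence between arithmetic families of $(\varphi,\Gamma)$-modules and of locally analytic representations of $\GL_2(F)$}
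\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a finite extension of $\qp$ and $A$ an affinoid algebra. We construct a Montr\'eal functor from an intrinsically defined category of $A$-linear locally $F$-analytic representations of $\GL_2(F)$ to Lubin--Tate $(\varphi,\Gamma)$-modules over the relative Robba ring. In rank two it inverts a correspondence $\Delta\mapsto\Pi(\Delta)$, which we construct without assuming that $\Delta$ is trianguline. Away from certain reducible fibres, the locally analytic $p$-adic Langlands correspondence in families thereby becomes an equivalence.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The $p$-adic Langlands correspondence as an equivalence}

For unitary Banach representations of $\GL_2(\qp)$, Colmez's construction $D\mapsto\Pi(D)$ is inverted by his Montr\'eal functor, and its image is known \cite{C10,Pa,CDP}. The theory over the Robba ring is less complete. In \cite{C16}, Colmez attached a locally analytic representation of $\GL_2(\qp)$ to each $(\varphi,\Gamma)$-module of rank two with coefficients in a field. He also treated trianguline Lubin--Tate modules for a finite extension $F$ of $\qp$, and suggested that the whole correspondence extends to $\GL_2(F)$. Gaisin and Rodrigues Jacinto then obtained the following result over an affinoid algebra $A$.

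\begin{theo}[\cite{GRJ}, Theorem 1.2]\label{old}
Let $F=\qp$ with $p>2$. Let $\Delta$ be an extension of $\R_A(\delta_2)$ by $\R_A(\delta_1)$ such that $\delta_1\delta_2^{-1}$ specializes nowhere to $\chi x^i$ or $x^{-i}$, $i\ge0$. Put $\omega=\delta_1\delta_2\chi^{-1}$. Then $\Delta$ extends to a $\GL_2(\qp)$-equivariant sheaf on $\PP$, and some locally analytic representation $\Pi(\Delta)$ over $A$ fits into an exact sequence
\begin{equation}\label{seq}
0\to\Pi(\Delta)^*\otimes\omega\to\Delta\boxtimes_\omega\PP\to\Pi(\Delta)\to0.
\end{equation}
\end{theo}

This does not say whether $\Pi(\Delta)$ is unique, whether it determines $\Delta$, or which families of representations occur. We answer these questions for every $F$ and every $p$, with no triangulation. Among related works, \cite{EGH} predicts a categorical correspondence over the Robba ring, \cite{DEG} proves its counterpart for \'etale modules and $\GL_2(\qp)$, and \cite{Wu} studies $\Delta\boxtimes\PP$ in families as a module over the Lie algebra. In the inverse direction, Breuil and Ding \cite{BD} attach to a representation a functor on $(\varphi,\Gamma)$-modules, which is known to be representable in particular cases (cf.\ also \cite{Ao}).

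Let $G=\GL_2(F)$. We describe a representation through its dual, a Fr\'echet module $M$ over the algebra $\D(G,A)$ of $F$-analytic distributions. Fix a locally $F$-analytic character $\omega\colon F^\times\to A^\times$ and a monic quadratic polynomial $Q$ over $A$ whose linear coefficient is $-\omega'(1)-1$. We say that $M$ has \emph{type} $(\omega,Q)$ if it has central character $\omega$ and is killed by $u^+u^-+Q(a^+)$; this just fixes its infinitesimal character. A $(\varphi,\Gamma)$-module $\Delta$ has type $(\omega,Q)$ if $Q(\nabla)\Delta\subset t\Delta$.

Let $H\subset G$ be the unramified non-split torus. Its distribution algebra $\D(H)$ with central character $\omega$ is the ring of functions on a relative curve $\widehat H$ over $\Sp A$. This curve is exhausted by affinoids with rings $\D(H)^{\le n}$, and has a Robba ring $\R(H)$ (cf.\ \S\ref{tori}). Put $K=\GL_2(\OO_F)$ and $\alpha=\mat\pi001$, where $\pi$ is a uniformizer.

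\begin{defi}\label{ell}
A module $M$ of type $(\omega,Q)$ is \emph{elliptic of rank $d$} if
\begin{enumerate}
\item it is finite projective of rank $d$ over $\D(H)$;
\item for $n$ large, the norms $\|\cdot\|_n$ induced on $M$ by the Banach modules $M_n=\D(H)^{\le n}\otimes_{\D(H)}M$ satisfy
$\|x\|_n\asymp\sup_{g\in K\alpha K}\|g^{-1}x\|_{n-1}$.
\end{enumerate}
\end{defi}

The second condition is the dual form of a generation property of analytic vectors considered by Colmez and Dospinescu \cite{CD}.

We extend every $\Delta$ of type $(\omega,Q)$ to a $G$-equivariant sheaf on $\PP=\PP(F)$. Its module of global sections $\Delta\boxtimes_\omega\PP$ turns out to be a vector bundle near the boundary of $\widehat H$. A \emph{lattice} is a $G$-stable submodule $M\subset\Delta\boxtimes_\omega\PP$ which is the module of sections of a coherent extension of this bundle to $\widehat H$. The quotient by a lattice is a locally analytic representation. Our main result provides the inverse functor, in any rank.

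\begin{theo}\label{A}
The functor $(\Delta,M)\mapsto M$ is a rank-preserving equivalence from the category of $(\varphi,\Gamma)$-modules of type $(\omega,Q)$ with a locally free lattice to the category of elliptic modules of type $(\omega,Q)$. The inverse is given by
\[
\Delta^I=\R^I\wot_{\R^+}M_n\quad(I\subset\,]n-2,n[\,,\ n\gg0),\qquad \Delta\boxtimes_\omega\PP=\R(H)\otimes_{\D(H)}M,
\]
where $\R^+$ acts as the distribution algebra of $\mat1{\OO_F}01$.
\end{theo}

In rank two, lattices always exist. Let $\Delta$ have rank two, with an isomorphism $\wedge^2\Delta\cong\R_A(\omega\chi)$, and let $Q$ be its Sen polynomial. Then $\Delta\boxtimes_\omega\PP$ is self-dual up to the twist by $\omega$. Call a point $y\in\Sp A$ \emph{exceptional} if $\Delta_y\boxtimes_\omega\PP$ has more than one lattice.

\begin{theo}\label{B}\leavevmode
\begin{enumerate}
\item There is a lattice $M$ with $M^\perp\subset M$, and any two lattices agree up to finite $A$-modules. For $\Pi(\Delta)=(\Delta\boxtimes_\omega\PP)/M$, the sequence \eqref{seq} is a complex whose only homology is the finite $A$-module $M/M^\perp$.
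\item If $y$ is exceptional then, after a finite extension of scalars, $\Delta_y$ is an extension of $\R(\delta_2)$ by $\R(\delta_1)$ with $(\delta_1\delta_2^{-1})^{\pm1}=\chi x^i$ for some $i\ge0$.
\item If no point is exceptional, the lattice is unique, locally free and compatible with affinoid base change, and \eqref{seq} is exact.
\item If $\Delta$ is an extension of $\R_A(\delta_2)$ by $\R_A(\delta_1)$ and $\delta_1\delta_2^{-1}$ specializes nowhere to $\chi x^i$, $i\geq 0$, then \eqref{seq} is exact for a lattice such that $\Pi(\Delta)$ is an extension of the principal series $B_A(\delta_2,\delta_1)$ by $B_A(\delta_1,\delta_2)$.
\end{enumerate}
\end{theo}

Part (4) contains Theorem \ref{old}. To combine the two theorems, define a \emph{polarization} of an elliptic module $M$ to be a perfect $A$-bilinear form on $\R(H)\otimes M$ such that
\begin{equation}\label{pol}
\{gx,gy\}=\omega(\det g)\{x,y\},\qquad\{y,x\}=-\omega(-1)\{x,y\}
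\end{equation}
and $M=M^\perp$. The corresponding representation is $\Pi=(\R(H)\otimes M)/M$, so that $M=\Pi^*\otimes\omega$.

\begin{theo}\label{C}
For every $F$ and $A$, the correspondence $\Delta\mapsto\Pi(\Delta)^*\otimes\omega$ is an equivalence between the groupoids of
\begin{itemize}
\item rank two $(\varphi,\Gamma)$-modules over $\R_A$ without exceptional points, with an isomorphism $\wedge^2\Delta\cong\R_A(\omega\chi)$;
\item polarized elliptic modules of rank two and central character $\omega$ such that no fibre of $\Pi$ has a non-zero finite dimensional subrepresentation.
\end{itemize}
\end{theo}

\begin{rema}
Exceptional points must be excluded from Theorem \ref{C}: the module $\R(\chi)\oplus\R$ has two lattices equal to their orthogonals. For $F=\qp$ and $A$ a $\qp$-affinoid algebra, the determinant of any $\Delta$ has the required form locally on $\Sp A$ \cite[Theorem 6.2.14]{KPX}. For $F\ne\qp$, our results concern $F$-analytic objects only. We do not know whether condition (2) of Definition \ref{ell} follows from condition (1).
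\end{rema}

\subsection{The construction of the two functors}

Dospinescu's formula \cite{Do} makes $\mathfrak{gl}_2$ act on $\Delta$. We integrate this action on one fixed annulus and spread it over $\PP$, in the spirit of the limit formulas of \cite{C10}. On a small ball, a torus acts almost like the unipotent group. This gives the structure of $\Delta\boxtimes_\omega\PP$ over $\R(H)$. For the split torus the same argument gives the known structure of $\Delta^{\psi=0}$ \cite{KPX,SV,St}. In the other direction, we localize $M_n$ along the unipotent group, and compute the rank of the result as the index of a Toeplitz operator.

The existence of a lattice rests on the orthogonality of the eigenvectors of $\psi$ to their images under the involution $w$. The link between $w$, the Iwasawa pairing and determinants is due to Colmez \cite{C10} and Nakamura \cite{Na}. Here the orthogonality is deduced from a difference equation for a determinant, so no density of trianguline points is needed.

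\medskip
\textbf{Structure of the paper.} After the preliminaries of \S\ref{s2}, we construct the sheaf in \S\ref{s3}. The functor of Theorem \ref{A} is shown to be fully faithful in \S\ref{s4} and essentially surjective in \S\ref{s5}. We study $\psi$ in \S\ref{s6}, and prove Theorems \ref{B} and \ref{C} in \S\ref{s7}.

\subsection{Notations}
Write $\OO=\OO_F$, $q=\#\OO/\pi$, $\Gamma=\OO^\times$ and $\chi(x)=xq^{-v_\pi(x)}$. Let $\Omega$ be a period of the Lubin--Tate group of $\pi T+T^q$. We fix a closed subfield $L\subset\mathbf C_p$ containing $F$ and $\Omega$ (for $F=\qp$ one may take $L=\qp$), and an $L$-affinoid algebra $A$. Analytic means $F$-analytic, and maps are $A$-linear and continuous. Put
\[
u(b)=\mat1b01,\quad\sigma_a=\mat a001,\quad w=\mat0110,\quad P=\mat{F^\times}F01,\quad P^+=\mat{\OO-\{0\}}\OO01,
\]
and $K_n=1+\pi^nM_2(\OO)$. Let $\g=\mathfrak{gl}_2(\OO)$, with its elements $a^+=\mat1000$, $u^+=\mat0100$, $u^-=\mat0010$. For $\gamma\in K$ and $Y\in\g$, let $b_\gamma(Y)$ be the upper right entry of $\gamma^{-1}Y\gamma$. Fix $\xi\in\g$ with $b_1(\xi)=1$ and with characteristic polynomial irreducible modulo $\pi$, and put $E=F[\xi]$, $H=E^\times$. Every $b_\gamma(\xi)$ is a unit, while $b_\gamma(u^+)$ is a unit if $\gamma\cdot0\in\OO$ and lies in $\pi^2\OO$ otherwise. Finally $e_j=(q-1)p^j$.

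\section{Preliminaries}\label{s2}

\subsection{The relative Robba ring}
Let $\R^+$ be the ring of functions on the open unit disc over $A$, with $\varphi(T)=\pi T+T^q$ and the Lubin--Tate action of $\Gamma$. Put $t=\Omega\log_{\rm LT}(T)$ and $\eta(b)=\exp(bt)$. By \cite{ST}, sending the Dirac mass at $b$ to $\eta(b)$ identifies $\D(\OO,A)$ with $\R^+$, and $|\Omega|=|p|^{1/(p-1)}|\pi|^{-1/(q-1)}$.

Fix $\rho_0\in p^{\mathbf Q}$ strictly between $|\pi|^{q/(q-1)}$ and $|\pi|^{1/(q-1)}$. A point has \emph{level} $r$ if $|T|=\rho(r):=\rho_0^{q^{-r}}$; only radii in $p^{\mathbf Q}$ are used. We write $\R^I$, $\R^{[r]}$ and $\R^{\le r}$ for the functions on the annulus of levels in $I$, on the circle of level $r$, and on the closed disc. Thus $\R=\R_A=\bigcup_r\R^{[r,\infty[}$. Put $c_n=|\Omega|\rho_0|\pi|^{-n}$, so that $c_0<|p|^{1/(p-1)}$. For integers $n\ge0$ and $I\subset[0,\infty[$ we have
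\begin{equation}\label{dec}
\R^{I+1}=\bigoplus_{b\in\OO/\pi}\eta(b)\varphi(\R^I),\quad
\R^{\le n}=\bigoplus_{b\in\OO/\pi^n}\eta(b)A\langle t/c_n\rangle,\quad
\R^{[n]}=\R^{\le n}\langle c_n/t\rangle .
\end{equation}
The first decomposition defines a left inverse $\psi$ of $\varphi$, of norm at most $|q|^{-1}$. The zeros of $t$ with level in $[n-1,n]$ are the primitive $\pi^n$-torsion points. They are simple and form one $\Gamma$-orbit.

A Banach $K$-module has \emph{level $n$} if, for some defining norm, $\|Y\|\le c_n$ for all $Y\in\g$, and $\exp(Y)$ acts by the exponential series for $Y\in\pi^n\g$. We use the same word for one-parameter groups. By \eqref{dec}, a $u(\OO)$-module of level $n$ is an $\R^{\le n}$-module.

A $(\varphi,\Gamma)$-module $\Delta$ comes from a finite projective module $\Delta^{[r,\infty[}$ of constant rank, with $\varphi^*\Delta^{I}\cong\Delta^{I+1}$. We always assume that $\Gamma$ acts analytically on $\Delta^I$ for compact $I$, and write $\nabla$ for the derivative of the action. The characteristic polynomial of $\nabla$ on $\Delta/t$ is invariant under $\varphi$ and $\Gamma$, so it has coefficients in $A$. This is the Sen polynomial. If $\Delta$ has rank two and determinant $\R(\omega\chi)$, then it has type $(\omega,Q)$ for its Sen polynomial $Q$, by Cayley--Hamilton.

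Put $\check\Delta=\mathrm{Hom}_\R(\Delta,\R(\chi))$. The pairing $\{x,y\}=\res((\sigma_{-1}x)(y)\,dt)$ on $\check\Delta\times\Delta$ is $P^+$-invariant and makes each module the continuous $A$-dual of the other. The summands $\eta(b)\varphi(\cdot)$ with different $b$ are orthogonal.

\subsection{Distributions on tori}\label{tori}
Let $S$ be $\Gamma$ or $H$. For $k$ large, identify $S_k=\exp(\pi^k\OO a^+)$, resp.\ $\exp(\pi^k\OO\xi)$, with $\OO$. Put $\D(\Gamma)=\D(\Gamma,A)$, and let $\D(H)$ be the quotient of $\D(H,A)$ on which $F^\times$ acts by $\omega$. Then $\D(S)$ is finite \'etale over $\D(S_k,A)=\R^+$, and defines a rigid space $\widehat S$. The rings
$\D(S)^I=\D(S)\otimes_{\R^+}\R^{I-k}$ do not depend on $k$, and we define $\D(S)^{\le n}$ and $\R(S)$ likewise. Let $\res f$ be the residue of $f\,d\nabla$, resp.\ $f\,d\xi$. It makes $\R(S)$ its own continuous dual, with $\D(S)^\perp=\D(S)$.

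After extending scalars to contain $E$, the Lie algebra is spanned by eigenvectors of $H$. These act on $\D(H)$-modules semilinearly, for translations of $\widehat H$ which preserve all large levels. So the formation of $\D(H)^I\otimes-$ respects actions of $\g$ at large levels.

We use three standard facts.
\begin{itemize}
\item A vector bundle of constant rank on a relative open disc or half-open annulus has a finite projective module of sections (cf.\ \cite[\S2.1]{KPX}).
\item A coherent sheaf on a relative closed disc or annulus, whose support misses the boundary circles, is finite over $A$.
\item If a quasi-isomorphism of bounded complexes of Banach modules over an affinoid algebra is completely continuous, the cohomology is finite (cf.\ \cite{Ki}).
\end{itemize}

\section{The $G$-module $\Delta\boxtimes_\omega\PP$}\label{s3}

Let $\Delta$ have rank $d$ and type $(\omega,Q)$. Fix an integer $s$ such that $\Delta$ is defined, and is of this type, on $[s-1,\infty[$. Put $J=[s,s+1]$.

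\subsection{The sheaf}
Let $\alpha$, $\sigma_a$, $u(b)$ act on $\Delta$ by $\varphi$, $\sigma_a$, $\eta(b)$, and the centre by $\omega$. Following \cite{Do}, put
\[
u^+=t,\qquad a^+=\nabla,\qquad u^-=-t^{-1}Q(\nabla).
\]
We have $\nabla t=t(\nabla+1)$, $\eta(b)\nabla\eta(-b)=\nabla-bt$ and $\varphi t=\pi t\varphi$. These identities show that we obtain an action of $\g$, with $Yg=g\Ad(g^{-1})(Y)$ for $g\in P^+$.

Choose $m$ so large that the exponential series defines an action of $K_{m-1}$ on $\Delta^J$, $\Delta^{[s]}$ and $\Delta^{[s+1]}$, which agrees with the given one on upper triangular matrices. Then $\Sigma=F^\times K_mP(\OO)$ acts on these spaces. For $h\in\Sigma$ and $b\in\OO$ we can write $hu(b)\alpha=u(b')\alpha h'$ with $h'\in\Sigma$, and
\begin{equation}\label{cocy}
h(\eta(b)\varphi x)=\eta(b')\varphi(h'x)\qquad(x\in\Delta^{[s]}).
\end{equation}
This is clear for upper triangular $h$. For $h=\exp(cu^-)$ it follows from the compatibility with $\g$, because $c\Ad(u(b)\alpha)^{-1}u^-\in\pi^{m-1}\g$.

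For $k\ge m$ put $G_k=K\alpha^k\Sigma$. The map $g\mapsto g\OO$ identifies $G_k/\Sigma$ with the set of fibres of $\PP\to\PP(\OO/\pi^k)$. Let $V^{[s+k,\infty[}$ be the Fr\'echet module of functions $v\colon\bigcup_{j\ge k}G_j\to\Delta^J$ such that
\[
v(gh)=h^{-1}v(g)\quad(h\in\Sigma),\qquad v(g\alpha)|_{s}=\psi\big(v(g)|_{s+1}\big).
\]
We define $V=\Delta\boxtimes_\omega\PP$ as the union of these modules. It does not depend on $m$ or $s$.

\begin{prop}\label{sheaf}\leavevmode
\begin{enumerate}
\item $V$ is the module of global sections of a $G$-equivariant sheaf, and $V\boxtimes\OO=\Delta$ compatibly with $P^+$ and $\g$.
\item Let $N$ be a $G$-module with central character $\omega$. Let $r\colon N\to\Delta^{[s,\infty[}$ be $P(\OO)$-equivariant, with $r\alpha^{-1}=\psi r$, and suppose that $N\to\Delta^J$ is $K_m$-equivariant for large $m$. Then $r$ is the restriction to $\OO$ of a $G$-map $N\to V$.
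\item Let $\check V$ be attached to $\check\Delta$, of type $(\omega^{-1},Q(1-\nabla))$. Then $\{\ ,\ \}$ extends to a perfect $G$-invariant pairing on $\check V\times V$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Fix $g\in G$. For $\gamma\in K$, write $g\gamma=\gamma'\mat a00{a'}\mat10c1$ with $\gamma'\in K$ and the other factors in a fixed compact set. Then $g\gamma\alpha^k=\gamma'\mat a00{a'}\alpha^k\mat10{c\pi^k}1$. For large $k$ this lies in $G_{k'}$, with $k'-k$ bounded. So $G$ acts on $V$ by left translation. For $U$ compact open, let $\Res_Uv$ be equal to $v(g)$ if $g\OO\subset U$ and to $0$ otherwise. This defines an equivariant sheaf.

By \eqref{cocy}, a section over $\OO$ is determined by its values at the $u(b)\alpha^k$, and the gluing condition need only be imposed there. By \eqref{dec}, these values amount to elements $\sum_b\eta(b)\varphi^k(v(u(b)\alpha^k))$ of $\Delta^{J+k}$ which agree on the common circles. Thus $V\boxtimes\OO=\Delta$, and the compatibilities are read off from this formula.

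(2) Send $x$ to the function $g\mapsto r(g^{-1}x)|_J$.

(3) The operators $t$ and $\nabla$ are skew-adjoint. Hence so is $u^-$, as one sees on a circle where $t$ is invertible. So the pairing on $\check\Delta^J\times\Delta^J$ is $\Sigma$-invariant. Now sum $\{v'(g),v(g)\}$ over a partition of $\PP$ into small balls $g\OO$. The sum is unchanged by refinement, hence is $G$-invariant. The pairing is perfect because $V=\Delta\oplus w\alpha\Delta$.
\end{proof}

In the situation of Theorem \ref{B} we have $\check V=V\otimes\omega^{-1}$. The resulting form on $V$ extends $\res(\sigma_{-1}x\wedge y)$ and satisfies \eqref{pol}.

\subsection{Restriction to tori}
For $I=J+k$, or $I$ an endpoint of $J+k$, restriction of functions to $G_k$ gives Banach $K$-modules
\begin{equation}\label{ind}
V^I=\bigoplus_{\gamma\in\PP(\OO/\pi^k)}\gamma\alpha^k\Delta^{I-k}.
\end{equation}
On the summand indexed by $\gamma$, and for $Y\in\g$, $b\in\OO$,
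\begin{equation}\label{approx}
\pi^kY\text{ acts as }b_\gamma(Y)t+O(\pi^k),\qquad\exp(b\pi^kY)\text{ acts as }\eta(b\,b_\gamma(Y))\,\epsilon_k(b).
\end{equation}
Here $\epsilon_k$ is a rigid analytic function on $\OO$ with values in operators, and $\epsilon_k\to1$ in Gauss norm as $k\to\infty$. Both assertions follow by conjugating the matrices by $\gamma\alpha^k$. They immediately give the next lemma.

\begin{lemm}\label{lev}
Let $n$ be large.
\begin{enumerate}
\item $V^{[n,n+1]}$ has level $n+1$, and $u(\OO)$ has level $n-1$ on $V^{[n,n+1]}\boxtimes(\PP-\OO)$.
\item On $V^{[n]}$, the operator $\xi$ is invertible, $(u^+\xi^{-1})^{e_j}\to\Res_\OO$, and $(\xi'\xi^{-1})^{e_j}\to1$ for every $K$-conjugate $\xi'$ of $\xi$.
\end{enumerate}
\end{lemm}

\begin{prop}\label{torus}
Let $(S,U)$ be $(H,\PP)$ or $(\Gamma,\OO^\times)$. For $n$ large, the action of $S$ makes $V^{[n,\infty[}\boxtimes U$ the module of sections of a vector bundle of rank $d$ on $\widehat S^{[n,\infty[}$, with sections $V^I\boxtimes U$ over $\widehat S^I$ for $I$ as in \eqref{ind}.
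\end{prop}

\begin{proof}
The group $S$ permutes transitively the summands of \eqref{ind} which lie in $U$. The stabilizer of one summand is $S_k$ modulo the centre. Take $\gamma=1$, resp.\ $\gamma=u(1)$, and let $Z$ be the operator by which $T\in\D(S_k,A)$ acts on this summand $\Delta^J$. By \eqref{approx}, $Z\to T$ in operator norm as $k\to\infty$.

Choose a norm with $\|T\|\le\rho(s+1)$ and $\|T^{-1}\|\le\rho(s)^{-1}$. If $\|Z-T\|\le\varepsilon\rho(s)$ with $\varepsilon<1$, then $\|Z^j-T^j\|\le\varepsilon|T^j|_J$ for all $j\in\mathbf Z$. So $Z$ defines a second $\R^J$-module structure on $\Delta^J$. Write $\Delta^J\oplus\Delta'=(\R^J)^N$, with basis $(x_i)$, and let $Z$ act as $T$ on $\Delta'$. The map $(f_i)\mapsto\sum f_i(Z)x_i$ is close to the identity, hence bijective. Thus the second structure is also projective of rank $d$. The same argument with the same basis applies to the two boundary circles. It remains to induce from $S_k$ to $S$ and to glue over $k$.
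\end{proof}

The formula $\res(\lambda\langle x,y\rangle)=\{x,\lambda y\}$, $\lambda\in\R(S)$, now defines a sesquilinear pairing $\langle\ ,\ \rangle$ on $(\check V\boxtimes U)\times(V\boxtimes U)$ with values in $\R(S)$. It is perfect, by Proposition \ref{sheaf}(3) and the self-duality of $\R(S)$. Since the modules are finitely generated, it comes from a perfect pairing of bundles on $\widehat S^{[n,\infty[}$ for large $n$. Note that
\begin{equation}\label{holo}
\langle x,y\rangle\in\D(S)\iff\{x,hy\}=0\text{ for all }h\in S.
\end{equation}

\section{Lattices}\label{s4}

Let $M\subset V$ be the module of sections of a coherent sheaf on $\widehat H$ extending $V^{[n,\infty[}$ for some $n$. By \eqref{holo}, $M^\perp\subset\check V$ is the module of sections of the dual sheaf. For $n$ large, pairing with finitely many elements of $M^\perp$ embeds $M_n$ in a finite free $\D(H)^{\le n}$-module. Hence $M_n$ is closed in $V^{[n]}$, and $M$ is closed in $V^{[n,\infty[}$. Since $\widehat H$ is quasi-Stein, $V^{[n,\infty[}/M=V^{[n]}/M_n$. So if $M$ is a lattice, $V/M$ is a locally analytic representation with dual $M^\perp$. The quotient of two nested lattices is finite over $A$.

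\subsection{Generation}
We call a $K$-stable submodule $N\subset V^{[n,\infty[}$ \emph{generating} if $\Res_\OO N$ generates the vector bundle $\Delta^{[n,\infty[}$.

\begin{lemm}\label{gen}
If $n$ is large and $N$ is generating, then $N$ generates the bundle $V^{[n,\infty[}$ on $\widehat H^{[n,\infty[}$.
\end{lemm}

\begin{proof}
We may assume that $E\subset L$ and that $N$ is closed, hence $\g$-stable. Let $W^I\subset V^I$ be the $\D(H)^I$-submodule generated by $N$. It is closed and $\g$-stable. As $n$ may be increased, it suffices to treat $I=[n]$ and $I=[n,n+1]$.

The ring $\D(H)[\xi^{-1}]$ is dense in $\D(H)^{[n]}$. So $W^{[n]}$ is the smallest closed $\g$-stable submodule which contains $N$ and on which $\xi$ is invertible. By Lemma \ref{lev}(2), every $K$-conjugate of $\xi$ is invertible on it, so it is $K$-stable. By the same lemma it is stable under $\Res_\OO$, and $t$ is invertible on $\Res_\OO W^{[n]}$. Thus $\Res_\OO W^{[n]}$ is an $\R^{[n]}$-module, and equals $\Delta^{[n]}$. Hence $W^{[n]}=V^{[n]}$.

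For $I=[n,n+1]$ it follows that $V^I/W^I$ is finite over $A$. The group $K_{n+1}$ preserves $W^I$. So $W'=\bigcap_{\gamma\in K}\gamma W^I$ is a finite intersection containing $N$, and $V^I/W'$ is finite. A surjective endomorphism of a finite module is bijective. Hence, if an automorphism of $V^I$ preserves $W'$, so does its inverse.

Let $T$ act through $u(\OO)$. Choose $e\ge1$ and $a\in L$ with $\rho(n-1)^e<|a|<\rho(n)^e$. By Lemma \ref{lev}(1), $(1+(T^e/a)^j)^{-1}$ tends to $1-\Res_\OO$. So $W'$ is stable under $\Res_\OO$, and then $\Res_\OO W'$ is stable under $T^{\pm1}$. Therefore $\Res_\OO W'=\Delta^I$, and $W'=V^I$.
\end{proof}

\begin{lemm}\label{lat}
Let $N\subset V^{[n,\infty[}$ and $N'\subset\check V^{[n,\infty[}$ be $G$-stable, generating and orthogonal. Then the closure of $N$ is a lattice.
\end{lemm}

\begin{proof}
Take $n$ large. By Lemma \ref{gen}, finitely many elements of $N'$ generate $\check V^{[n]}$. By \eqref{holo}, pairing with them embeds $\D(H)^{\le n}N\subset V^{[n]}$ in a finite free $\D(H)^{\le n}$-module. So this module is finite, and its restriction to the circle is $V^{[n]}$. Gluing it to $V^{[n,\infty[}$ gives a coherent sheaf on $\widehat H$ generated by $N$. Its module of sections contains $N$ as a dense subspace and is closed in every $V^{[n',\infty[}$, $n'\geq n$. It is therefore $G$-stable.
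\end{proof}

\subsection{Full faithfulness}
\begin{prop}\label{ff}
A locally free lattice is elliptic of rank $d$. If $M_i\subset V_i=\Delta_i\boxtimes_\omega\PP$ are two such lattices, every $G$-map $f\colon M_1\to M_2$ comes from a unique morphism $\Delta_1\to\Delta_2$.
\end{prop}

\begin{proof}
We may compute $\|\cdot\|_n$ in $V^{[n]}$. The decomposition $V^{[n]}=\bigoplus_\gamma\gamma\alpha\Delta^{[n-1]}$ gives one inequality of Definition \ref{ell}(2). For the other, the restrictions of $\alpha^{-1}x$ to $\OO$ and to its complement are bounded at level $n-1$ by multiples of $\|x\|_n$ and $\|x\|_{n-2}$ respectively, and $\|x\|_{n-2}=O(\|x\|_n)$ on $M$.

Extend $f$ to an $\R(H)$-linear map $\tilde f\colon V_1\to V_2$. It commutes with $\g$ by \S\ref{tori}. It is the only continuous extension commuting with $\xi$. Indeed, $\xi$ is injective on $V_2$, and the $x$ with $\xi^jx\in M_1$ for some $j$ are dense, because the coordinate of $\D(H_k,A)$ divides $\xi$. This uniqueness gives $g\tilde fg^{-1}=\tilde f$ for all $g\in G$. By Lemma \ref{lev}(2), $\tilde f$ commutes with $\Res_\OO$. So it is induced by a $P^+$-map $\Delta_1\to\Delta_2$. Such a map is $\R^+$-linear, hence $\R$-linear by density of $\R^+[1/T]$.
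\end{proof}

\section{The inverse functor}\label{s5}

Let $M$ be elliptic of rank $d$, and let $n$ be large. Let $\gamma$ run through $q+1$ representatives of $K/(K\cap\alpha K\alpha^{-1})$, one of them being $w$. Write $M_\gamma$ for the completion of $M$ for $x\mapsto\|(\gamma\alpha)^{-1}x\|_{n-1}$. Ellipticity says that $K$ acts boundedly on $M_n$ and that $M_n\to\bigoplus_\gamma M_\gamma$ is a closed embedding.

\subsection{Localization on a circle}
\begin{lemm}\label{levn}
For $n$ large, $M_n$ has level $n$.
\end{lemm}

\begin{proof}
The Lie algebra acts boundedly on $M_n$, by \S\ref{tori}. As $\D(K,A)\times M\to M$ is continuous, there is one $N$ such that the orbit maps $K_N\to M_n$ of all elements of $M$ are analytic. So $M_n$ has some level. It thus suffices to show that if $M_{n-1}$ has level $N\ge n$, then so does $M_n$.

Put $\g'=\g\cap\Ad(\gamma\alpha)\g$, so that $\g=\g'+\OO\xi$. A product of $j$ elements of $\g$ is an $\OO$-combination of products $Y_1\cdots Y_a\xi^b$ with $Y_i\in\g'$ and $a+b\le j$. As maps $M_n\to M_\gamma$, these have norm at most $Cc_N^j$, with $C$ independent of $j$. By the closed embedding, $\g$ has norm at most $c_N$ for an equivalent norm on $M_n$. Likewise, write elements of $K_N$ as $\exp(Y')\exp(b\xi)$ with $Y'\in\pi^N\g'$ and $b\in\pi^N\OO$. This shows that orbit maps $K_N\to M_\gamma$ are rigid analytic. Hence they are given by their Taylor series.
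\end{proof}

\begin{lemm}\label{circ}
Put $C=\D(H)^{[n]}\otimes M$. The action of $K$ on $M_n$ extends to an action of level $n$ on $C$. There is a $\g$-stable decomposition $C=\bigoplus_\gamma C_\gamma$ with the following properties.
\begin{enumerate}
\item For $Y\in\g$, the operator $Y\xi^{-1}-b_\gamma(Y)/b_\gamma(\xi)$ has norm $<1$ on $C_\gamma$.
\item $H$ permutes the $C_\gamma$ transitively.
\item The action of $u(\OO)$ makes $C_\OO=\bigoplus_{\gamma\ne w}C_\gamma$ an $\R^{[n]}$-module, and $C_w$ an $\R^{\le n-2}$-module.
\end{enumerate}
\end{lemm}

\begin{proof}
Put $c=c_n>1$. Let $N$ be a Banach $\g$-module with $\|Y\|\le c$ for all $Y\in\g$. Let $N^\flat$ be the Hausdorff completion of $N[\xi^{-1}]$ for the seminorm $\|\xi^{-j}x\|=\lim_ic^{-i-j}\|\xi^ix\|$. The rule $Y\xi^{-1}=\sum_{i\ge0}\xi^{-1-i}(\mathrm{ad}\,\xi)^i(Y)$ extends the action of $\g$ to $N^\flat$, with the same bound. A $\g$-map from $N$ to a Banach module on which $\|\xi^{-1}\|\le c^{-1}$ extends uniquely to $N^\flat$. The construction preserves isometries, and $M_n^\flat=C$.

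By Lemma \ref{levn} for $n-1$, on $M_\gamma$ we have $\|Y\|\le c$ and $\|Y-b_\gamma(Y)b_\gamma(\xi)^{-1}\xi\|\le|\pi|c$. So $C_\gamma=M_\gamma^\flat$ satisfies (1), and $C$ is a closed submodule of $\bigoplus C_\gamma$. For $Y=\Ad(\gamma)u^-$, the limit of $(Y\xi^{-1})^{e_j}$ is $1-E_\gamma$, where $E_\gamma$ is the projector onto $C_\gamma$. Thus $C$ is stable under the $E_\gamma$. As it has dense image in each summand, $C=\bigoplus C_\gamma$.

By (1), every $K$-conjugate $\xi'$ of $\xi$ has an inverse of norm $c^{-1}$ on $C$. So the universal property extends the action of $K$. The above limits are unchanged if $\xi'$ replaces $\xi$, so $K$ permutes the $C_\gamma$ as it permutes $\PP(\OO/\pi)$. By the uniqueness of extensions, an element which acts by the exponential series on $M_n$, or on $M_w$, does so on $C$, or on $C_w$. Now $u(\OO)$ has level $n-2$ on $M_w$, and $t$ has an inverse of norm $c^{-1}$ on $C_\OO$. This gives (3).
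\end{proof}

\subsection{Localization along the unipotent group}
Let $I\subset\,]n-2,n[$ be compact, and write $z$ for the coordinate of $\R^I$. Put
\[
\Delta_n^I=\coker\big(T-z\colon M_n\wot_A\R^I\to M_n\wot_A\R^I\big).
\]

\begin{lemm}\label{rank}
$\Delta_n^I$ is finite projective of rank $d$ over $\R^I$.
\end{lemm}

\begin{proof}
Choose an $A$-linear projector $\mathrm{pr}\colon C\to M_n$. Let $\mathfrak A$ be the set of operators $a$ on $C$ such that $(1-\mathrm{pr})a|_{M_n}$ is completely continuous. It is a closed algebra containing $K$, $\g$ and $\xi^{-1}$. By Lemma \ref{circ}(1) it contains the $E_\gamma$ and $t^{-1}E_\OO$, where $E_\OO=1-E_w$. Hence it contains $T^{-1}E_\OO$. On $C\wot\R^I$ we have
\[
(T-z)^{-1}=\sum_{j\ge0}z^jT^{-j-1}E_\OO-\sum_{j\ge0}z^{-j-1}T^jE_w .
\]
So $\mathrm{pr}\circ(T-z)^{-1}$ is a right inverse of $T-z$ on $M_n\wot\R^I$, up to a completely continuous operator. Therefore $\Delta_n^I$ is finite. Moreover $T-z$ remains injective modulo every maximal ideal, so $\Delta_n^I$ is flat.

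To compute the rank $d'$, we specialize $A$ to a field and enlarge that field if necessary. For $a\in\mathfrak A^\times$, let $\deg a$ be $\dim\coker-\dim\ker$ for the Fredholm operator $\mathrm{pr}\circ a$ on $M_n$. This is a locally constant homomorphism, so it vanishes if $a^{e_j}\to1$. Take a scalar $\tau$ with $|\tau|$ slightly less than $c_n$. The function $t-\tau$ has $q^n$ zeros of level at most $n$, all with level in $]n-2,n[$. Hence $\deg(t-\tau)=q^nd'$. On the other hand, Lemma \ref{circ} gives
\[
\deg(1-t/\tau)=\deg\big((t/\tau)E_\OO+E_w\big)=\deg\big((\xi/\tau)E_\OO+E_w\big)=\frac q{q+1}\deg\xi .
\]
The last equality holds because $\xi/\tau$ is the product of the $q+1$ conjugate operators $(\xi/\tau)E_\gamma+1-E_\gamma$. Finally $\deg\xi=d\,[H:F^\times H_n]=d(q+1)q^{n-1}$. So $d'=d$.
\end{proof}

\subsection{The Frobenius}
\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{ff}, it remains to realize $M$ as a lattice.

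\emph{Step 1: the bundle.} Over $]n-1,n[$, the map $\Delta_{n+1}\to\Delta_n$ has dense image. So it is surjective, and it is bijective by Lemma \ref{rank}. Thus the $\Delta_n$ glue to a bundle $\Delta$ with an analytic action of $\Gamma$. It is generated by the image of a $P(\OO)$-map $r\colon M\to\Delta$. Since $Q(\nabla)r(x)=-t\,r(u^-x)$, we have $Q(\nabla)\Delta\subset t\Delta$.

The map $\alpha^{-1}\colon M_{n+1}\to M_n$ induces a $\Gamma$-map $\psi\colon\Delta^{I+1}\to\Delta^I$ with $\psi(\varphi(f)x)=f\psi(x)$ and $\psi r=r\alpha^{-1}$. It is surjective. We obtain a linear $\Gamma$-map
\[
\Psi\colon\Delta\to\varphi^*\Delta,\qquad x\mapsto\sum_{b\in\OO/\pi}\eta(b)\otimes\psi(\eta(-b)x).
\]

\emph{Step 2: $\Psi$ is generically bijective.} Take a level $\ell$ slightly less than $n$. On $M_n\wot\R^{[\ell]}$, hence on $\Delta^{[\ell]}$, we have $\|\nabla\|\le c_n$ for a suitable norm. Thus $\|\pi t^{-1}\nabla\|<1$ on $\Delta^{[\ell]}$. Now $t^{-1}\nabla$ acts on the summand $\eta(b)\otimes\Delta^{[\ell]}$ of $\varphi^*\Delta$ as $b+\pi t^{-1}\nabla$. So the projectors onto these summands are limits of polynomials in $t^{-1}\nabla$. They preserve the image of $\Psi$, which surjects onto each summand. Hence $\Psi$ is bijective on the circle of level $\ell+1$.

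\emph{Step 3: $\Psi$ is bijective near the boundary.} We may suppose $\Sp A$ connected. In the fibre at $y\in\Sp A$, the zeros of $\det\Psi$ form a locally finite $\Gamma$-stable set, so they are torsion points. Let $m_j(y)\ge0$ be their multiplicity at the primitive $\pi^j$-torsion points. Let $\mathrm{tr}_j\in A$ be the trace of $\nabla$ on $\Delta/t$ at these points. Since $\det\Psi$ is $\Gamma$-equivariant and $\nabla t=t$, we have $m_j(y)=(\mathrm{tr}_j-\mathrm{tr}_{j-1})(y)$. An analytic function with integer values takes a single value on $\Sp A$, so $m_j$ is independent of $y$. Each $\mathrm{tr}_j(y)$ is a sum of $d$ roots of $Q_y$, so it lies in a finite set. Hence $m_j=0$ for large $j$.

\emph{Step 4: the lattice.} The formula $\varphi(x)=\Psi^{-1}(1\otimes x)$ now makes $\Delta$ a $(\varphi,\Gamma)$-module of type $(\omega,Q)$, whose operator $\psi$ is the one above. The map $r$ commutes with $\g$. Its restriction to $J$ factors through some $M_n$, so it commutes with $K_m$ for large $m$. Proposition \ref{sheaf}(2) gives a $G$-map $M\to V$ with generating image. By Lemma \ref{gen}, the maps $\D(H)^I\otimes M\to V^I$ are surjective at large levels. They are bijective, since both sides have rank $d$. So $M$ is a lattice.
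\end{proof}

\section{The eigenvectors of $\psi$}\label{s6}

In this section and the next, $\B$ is the ring of functions over $A$ on an annulus $\lambda_1\le|X|\le\lambda_2$, and $\Delta_\B$ is the base change of $\Delta$.

\subsection{Two contraction arguments}
We adapt the method of \cite[\S6.2]{KL}. Write $\Delta^{[s-1,\infty[}$ as a direct summand of a free module, and let $x_i\in\Delta$ be the projections of the basis vectors. Let $r\in J$ and $\theta=\rho(r+1)/\rho(r)>1$. For $x\in\Delta^{[r]}$, let $x^+$ and $x^-$ be the projections to $\Delta$ of its terms of degree $\ge N'$ and $<N$ in $T$. Then
\begin{equation}\label{split}
\|x^+\|_{r-1}\le C\theta^{-qN'}\|x\|_r,\qquad\|x^-\|_{r+1}\le C\theta^{N}\|x\|_r,
\end{equation}
with $C$ independent of $r$, $N$ and $N'$.

\begin{lemm}\label{surj}
For every $a\geq s$, the cokernel of $\psi-X$ on $\Delta_\B^{[a,\infty[}$ is finite over $\B$. There are annuli with $\lambda_1$ and $\lambda_2/\lambda_1$ arbitrarily large for which all these cokernels vanish.
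\end{lemm}

\begin{proof}
As $x\equiv X^{-j}\psi^jx$ modulo the image, we may take $a=r=s$. Put $\Theta x=X\varphi x^++X^{-1}\psi x^-$. Then
\[
(\psi-X)(\varphi x^+-X^{-1}x^-)=x^++x^--\Theta x .
\]
Suppose that $\lambda_2\theta^{-qN'}$ and $\lambda_1^{-1}\theta^N$ are small. Then $\Theta$ contracts $\|\cdot\|_s$, by \eqref{split}. Also $\|\Theta x\|_{s+k+1}\le C_k\max(\|x\|_{s+k},\|x\|_s)$. So $\sum\Theta^j$ converges on $\Delta_\B^{[s,\infty[}$. Taking $N'=-N$ large proves finiteness, since $x-x^+-x^-$ lies in a finite module. Taking $N'=N$ large proves the second assertion, since $q>1$.
\end{proof}

For $\lambda<\Lambda$, let $\mathscr S(\lambda,\Lambda)$ be the module of functions $z\colon P\to\Delta^{[s,\infty[}$ such that
\[
z(gh)=h^{-1}z(g)\ \ (h\in P(\OO)),\quad z(g\alpha)=\psi z(g),\quad\|z(g)\|_J=O(\min(\lambda^n,\Lambda^n)),
\]
where $n=v_\pi(\det g)$. These are sections of our sheaf over $F$ which have moderate growth and decay at $\infty$. The group $P$ acts on them by left translation.

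\begin{lemm}\label{temp}
There is a $\lambda$ such that, for every $\Lambda>\lambda$, the elements $z(1)$ with $z\in\mathscr S(\lambda,\Lambda)$ generate the bundle $\Delta^{[s,\infty[}$.
\end{lemm}

\begin{proof}
Let $\widetilde\Delta^I$ be the Banach module of bounded functions $f\colon F\to\Delta^I$ with $f(b+b')=\eta(-b')f(b)$ for $b'\in\OO$. The formula $(\Phi^{-1}f)(b)=\psi f(\pi b)$ defines an isomorphism $\Phi\colon\widetilde\Delta^I\to\widetilde\Delta^{I+1}$. Define $x^\pm$ on representatives of $F/\OO$, with $N'=N$ large. For $r\in J$, choose $a\in L$ such that $|a|\theta^{-qN}$ and $|a|^{-1}\theta^N$ are small. One $N$ serves for all $r$, and $|a|$ is then bounded by some $\lambda$.

View $y=T^Nx_i$ as a function supported on $\OO$. By \eqref{split}, the equation
\[
x-a\Phi x^+-a^{-1}\Phi^{-1}x^-=a\Phi y-a^{-1}\Phi^{-1}y
\]
has a solution $x\in\widetilde\Delta^{[r]}$, which is small compared with $\rho(r)^N$. Then $f_i=x^++y-a^{-1}\Phi^{-1}(x^--y)$ lies in $\widetilde\Delta^{[r-1,r]}$ and satisfies $f_i=a\Phi f_i$ at level $r$. This equation extends $f_i$ to $[r-1,\infty[$. At level $r$, $f_i-y$ is small compared with $\rho(r)^N$. So at level $r+k$, the elements
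$f_i(0)=a^k\sum_b\eta(b)\varphi^k(f_i(\pi^{-k}b))$
differ from the generators $a^k\varphi^k(T^Nx_i)$ by a matrix close to the identity. They therefore generate on all these circles.

Put $z(u(b)\alpha^n\sigma)=a^n\sigma^{-1}f_i(\pi^{-n}b)$ for $\sigma\in\Gamma$. This function satisfies the two equations and is $O(|a|^n)$. For $b\in\OO$, applying $(u(b)-1)^j$ preserves this bound, and gains a factor $O(|\pi|^{-jn})$ for $n\le0$. For $j$ large the result lies in $\mathscr S(\lambda,\Lambda)$. Its value at $1$ is $(\eta(b)-1)^jf_i(0)$, and the only common zero of the $\eta(b)-1$ is $T=0$.
\end{proof}

\subsection{An orthogonality relation}
From now on $\Delta$ is as in Theorem \ref{B}.

\begin{prop}\label{orth}
Suppose that $\lambda_1\le|\pi|\lambda_2$ and that $\psi-X$ is surjective on $\Delta_\B^{[s,\infty[}$. Then
\[
\{w\Res_{\OO^\times}z,\Res_{\OO^\times}z'\}=0\qquad\text{for all }z,z'\in\Delta_\B^{\psi=X}.
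\]
\end{prop}

\begin{proof}
We are free to enlarge $L$. Write $\Gamma$ as the product of a finite group and a torsion-free one. The logarithm embeds the latter in some $\pi^{-j}\OO$ with finite index. So each component of $\widehat\Gamma$ is the quotient of the open disc by a finite group of translations, and is again an open disc.

\emph{Step 1: an alternating form.} On $\Delta^{\psi=0}=V\boxtimes\OO^\times$, define $\beta(x,y)\in\R(\Gamma)$ by $\res(f\beta(x,y))=\{wx,fy\}$. By \eqref{pol}, we have $\{w\sigma_ax,y\}=\{wx,\sigma_ay\}=-\{w\sigma_ay,x\}$. So $\beta$ is bilinear and alternating, and it is perfect by \S\ref{s3}. Thus it trivializes $\wedge^2\Delta^{\psi=0}$ near the boundary of $\widehat\Gamma$.

Let $\tau$ be the map $(X,\kappa)\mapsto(X/\pi,\kappa x)$, where $\kappa\in\widehat\Gamma$ and $x$ is the identity character. Then $\tau^*[a]=a[a]$, $\tau^*\nabla=\nabla+1$, and $ft=t\,\tau^*f$ for $f\in\R(\Gamma)$. We have $wt=u^-w$ and $u^-t=-Q(\nabla+1)$, and $u^-$ is skew-adjoint. Therefore
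\begin{equation}\label{diff}
\tau^*\beta(tx,ty)=Q(\nabla+1)\beta(x,y).
\end{equation}

\emph{Step 2: extension to the interior.} For large integers $a\le b$, consider the complex
\[
\mathscr K^{a,b}=\big[\Delta_\B^{[a,b+1]}\xrightarrow{\psi-X}\Delta_\B^{[a,b]}\big]
\]
in degrees $0$ and $1$. On the cokernel of the restriction $\mathscr K^{a,b}\to\mathscr K^{a+1,b}$, the map $\psi$ is zero and the map $X$ is bijective, by the sheaf property. So this restriction is a quasi-isomorphism. On the cokernel of $\mathscr K^{a,b+1}\to\mathscr K^{a,b}$, the map $X$ is zero and $\psi$ is surjective. Hence $\Res_{\OO^\times}$ gives a quasi-isomorphism
\begin{equation}\label{cone}
\mathrm{Cone}(\mathscr K^{a,b+1}\to\mathscr K^{a,b})\simeq\mathrm{Cone}\big(\Delta_\B^{[a+1,b+2],\psi=0}\to\Delta_\B^{[a+1,b+1],\psi=0}\big).
\end{equation}

Let $\zeta$ be a coordinate on each disc of $\widehat\Gamma$. For an affinoid $W\subset\widehat\Gamma$ and a Banach $\D(\Gamma)$-module $N$, define $\Loc_WN$, disc by disc, as the complex given by $\zeta\otimes1-1\otimes\zeta$ on $N\wot_A\OO(W)$, in degrees $-1$ and $0$. If $N$ is the module of sections of a bundle on an annulus, this computes its sections over the intersection with $W$.

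Fix $a$, then $n\gg a$, then $b\gg n$. Let $W=\widehat\Gamma^{\le n}$, with boundary $\partial W=\widehat\Gamma^{[n]}$. We regard both as spaces over $\B$. By Proposition \ref{torus}, $\Loc_W$ kills \eqref{cone}. So $\Loc_W\mathscr K^{a,b+1}\to\Loc_W\mathscr K^{a+1,b}$ is a completely continuous quasi-isomorphism. The terms are flat, so $\Loc_W\mathscr K^{a,b}$ is a perfect complex. The same holds over $\partial W$, compatibly with restriction, as one checks modulo maximal ideals. Its $H^1$ is finite and is the quotient by a dense submodule, so it vanishes.

Since $n\gg a$, the group $\Gamma$ has level less than $n$ on $\mathscr K^{a,a}$ and on $\Delta^{[a+1]}$. So $\Loc_{\partial W}$ kills them. By \eqref{cone} and induction on $b$, $\Res_{\OO^\times}$ identifies $\Loc_{\partial W}\mathscr K^{a,b}$ with the rank two bundle $\Delta_\B^{[n],\psi=0}$.

Thus $\Loc_W\mathscr K^{a,b}$ is represented by a map of finite projective modules in degrees $-1$ and $0$. This map is injective, since it is so on $\partial W$. Let $\mathscr C$ be its cokernel and $\mathscr L=\det\mathscr C$ its determinant \cite{KM}. There is a canonical map $\wedge^2\mathscr C\to\mathscr L$, and $\beta$ trivializes $\mathscr L$ on $\partial W$. The elements $z,z'$ define sections of $\mathscr C$, and the number to be computed is $\res\beta(z\wedge z')$. It therefore suffices to show that $\beta$ extends to $W$ over each artinian quotient of $\B$.

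\emph{Step 3: multiplication by $t$.} The complex $\mathscr K^{a,b}$ of $\Delta/t$ is quasi-isomorphic to $\Delta_\B^{[b,b+1]}/t$. This module is induced from the action of $1+\pi^{b+1}\OO$ on the fibre $D$ of $\Delta$ at a primitive $\pi^{b+1}$-torsion point. Through $\varphi$, this is a fibre at a torsion point of fixed order. So for $b$ large the action is the exponential of the Sen operator $\Theta_{\rm Sen}$. It follows that the functor $\Loc_W$ gives an exact sequence
\[
0\to\mathscr C(t\Delta)\to\mathscr C(\Delta)\to\coker\big(\nabla-\Theta_{\rm Sen}\text{ on }D\otimes\OO(W)\big)\to0 .
\]
The determinant of $\nabla-\Theta_{\rm Sen}$ is the non-zero-divisor $Q(\nabla)$. Over $\lambda_1\le|X|\le|\pi|\lambda_2$, multiplication by $t$ identifies $\mathscr C(\Delta)$ with $\tau^*\mathscr C(t\Delta)$. Hence $Q(\nabla+1)^{-1}\det(t)$ is an isomorphism $\mathscr L\cong\tau^*\mathscr L$ there. By \eqref{diff}, it carries $\beta$ to $\tau^*\beta$.

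\emph{Step 4: the difference equation.} Choose a connection on $\mathscr L$ along $W$. It defines a $1$-form $\nu=d\beta/\beta$ on $\partial W$, whose class modulo forms on $W$ is independent of the choice. By Step 3 this class is $\tau$-invariant. For $g\in\Gamma$, write $\res([g]\nu)=\sum_j\nu_j(g)X^j\in\B$. Invariance gives
\[
(1-g^{-1}\pi^{-j})\,\nu_j(g)=0 .
\]
So $\nu_j(g)=0$ unless $j=0$ and $g=1$, and then also in that case by continuity in $g$. The $[g]$ span a dense submodule of $\OO(W)$. Hence $\nu$ extends to $W$.

Over an artinian quotient of $\B$, the bundle $\mathscr L$ is trivial, and $\beta$ is a unit on each boundary circle. Factor it as $\zeta^j\beta^+\beta^-$, where $\beta^+$ is a unit on the disc, and $\beta^-$ is a unit on the exterior disc with value $1$ at infinity. The polar part $j\,d\zeta/\zeta+d\beta^-/\beta^-$ of $\nu$ is zero. Thus $j=0$ and $\beta^-=1$, as required.
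\end{proof}

\section{Construction of the correspondence}\label{s7}

Fix $\lambda$ as in Lemma \ref{temp}, and put $\lambda_0=\lambda/|q|$. Call $v\in V$ \emph{tempered} if $\sup_{g\in K\alpha^k}\|v(g)\|_J=O(\lambda_0^k)$. If $z\in\mathscr S(\lambda,\Lambda)$ and $f\in\R^{[n,\infty[}$ is bounded, then $fz(1)$ is tempered, because $\psi$ has norm at most $|q|^{-1}$ on functions. By Lemma \ref{temp}, tempered vectors are dense in $V^{[n,\infty[}$. Below, an estimate $O(\cdot)$ in $V$ holds for each seminorm of some $V^{[n,\infty[}$.

\subsection{Extension to infinity}
For $z,z'\in\Delta_\B$ we have, in $V_\B=\Delta_\B\oplus w\alpha\Delta_\B$,
\begin{equation}\label{alpha}
(\alpha^{-1}-X)(z+w\alpha z')=(\psi-X)z+w\alpha\big(\omega(\pi)^{-1}w\Res_{\OO^\times}z+(\omega(\pi)^{-1}\varphi-X)z'\big).
\end{equation}
The operator $\omega(\pi)^{-1}\varphi-X$ is the transpose of $\psi-X$. If $\psi-X$ is surjective on each $\Delta_\B^{[a,\infty[}$, the open mapping theorem therefore gives
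\begin{equation}\label{transp}
(\omega(\pi)^{-1}\varphi-X)\Delta_\B=(\Delta_\B^{\psi=X})^\perp .
\end{equation}

\begin{prop}\label{iso}
For arbitrarily large $\lambda_2$ there is a submodule $N_0\subset V$ with the following properties. Its elements satisfy $\alpha^kv=O(\lambda_2^{-k})$ as $k\to+\infty$. The module $N=A[G]N_0$ lies in some $V^{[n,\infty[}$, and is generating and isotropic.
\end{prop}

\begin{proof}
By Lemma \ref{surj}, choose an annulus to which Proposition \ref{orth} applies, with $\lambda_1>\lambda_0$. Take $\Lambda>\lambda_2$. For $z\in\mathscr S(\lambda,\Lambda)$, the series $\mathbf z=\sum_{k\in\mathbf Z}X^{-k}z(\alpha^k)$ converges in $\Delta_\B^{[s,\infty[}$, and $\psi\mathbf z=X\mathbf z$. By Proposition \ref{orth}, \eqref{alpha} and \eqref{transp}, there is a $\mathbf z'$ such that $\mathbf v=\mathbf z+w\alpha\mathbf z'$ satisfies $\alpha^{-1}\mathbf v=X\mathbf v$. Applying $\psi$ to the equation for $\mathbf z'$ shows that it is an eigenvector of $\psi$ with invertible eigenvalue. So $\mathbf z'$ is defined on $[s,\infty[$, and $\mathbf v\in V_\B^{[n,\infty[}$ with $n$ independent of $z$.

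Write $\mathbf v=\sum_kX^{-k}\alpha^{-k}v$. Then $v=v(z)$ restricts to $z$ on $F$, and
\begin{equation}\label{decay}
\alpha^kv=O(\lambda_2^{-k}),\qquad\alpha^{-k}v=O(\lambda_1^k)\qquad(k\to+\infty).
\end{equation}
The first estimate characterizes $v$ among the extensions of $z$. Indeed, let $v'$ satisfy it and be supported at $\infty$. For tempered $x\in\Delta$ we have $\{wv',x\}=\{w\alpha^kv',\psi^kx\}=O((\lambda_0/\lambda_2)^k)$. Hence $v'=0$.

The group $P$ preserves the first estimate, so $z\mapsto v(z)$ is $P$-equivariant. Let $N_0$ be its image. As $G=KF^\times P$, we have $N=A[K]N_0\subset V^{[n,\infty[}$. It is generating by Lemma \ref{temp}. For $v,v'\in N_0$, \eqref{decay} gives
\[
\{wv,v'\}=\{w\alpha^{-k}v,\alpha^kv'\}=O((\lambda_1/\lambda_2)^k),
\]
so $\{wv,v'\}=0$. Thus $\{gv,v'\}=0$ for $g$ in the dense set $F^\times PwP$, hence for all $g\in G$.
\end{proof}

\subsection{Comparison of lattices}
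\begin{lemm}\label{growth}
Let $M$ be a lattice. There is a $\mu$ such that the $v\in M$ with $\alpha^kv=O(\mu^{|k|})$, $k\in\mathbf Z$, are dense in $M$.
\end{lemm}

\begin{proof}
We first show that tempered vectors are dense in $M$. Choose finitely many $z_i\in\mathscr S(\lambda,\Lambda)$ such that the $z_i(1)$ generate $\Delta^{[n,n+1]}$. The map
\[
(f_i,f_i')\mapsto\sum f_iz_i(1)+w\sum f_i'z_i(1)
\]
from a power of $\R^{[n,n+1]}$ to $V^{[n]}/M_n$ is surjective. Truncating the $f_i,f_i'$ above a large degree changes it by an operator of small norm, so it remains surjective. Truncated series are bounded on $[n,\infty[$. Hence any null sequence in $V^{[n]}/M_n=V^{[n,\infty[}/M$ lifts to a null sequence of tempered vectors. We can therefore correct tempered approximations to an element of $M$ so that they lie in $M$.

Let $v\in M$ be tempered, and put $v_k=\alpha^{-k}v$. The identity $v_k=\Res_\OO v_k+\alpha^{-1}\Res_{w\OO}v_{k-1}$ gives, for large $j$,
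\[
\|v_k\|_j\le\max\big(O(\lambda_0^k),C_j\|v_{k-1}\|_{j-1}\big),
\]
with $C_j$ independent of $v$. On $M$ we have $\|\cdot\|_{j-1}=O(\|\cdot\|_j)$. So $\|v_k\|_j=O(\mu^k)$ for one $j$, with $\mu\geq\lambda_0$ depending only on $M$. By induction the same holds for all larger $j$. Applying this to $wv$ bounds $\alpha^kv$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(1)]
By Proposition \ref{iso} and Lemma \ref{lat}, the closure $M_0$ of $N$ is an isotropic lattice. So $M=M_0^\perp$ is a lattice containing $M^\perp$. Let $M'$ be any lattice, and let $v'\in M'$ be as in Lemma \ref{growth}. If $\lambda_2$ is large enough in terms of $M'$, then
$\{v,v'\}=\omega(\pi)^{-k}\{\alpha^kv,\alpha^kv'\}\to0$ for $v\in N_0$. Thus $M'\subset M_0^\perp$. Hence any two lattices are contained in a third. The remaining assertions follow from the remarks opening \S\ref{s4}.
\end{proof}

\subsection{The trianguline case}
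\begin{proof}[Proof of Theorem \ref{B}(4)]
The modules $\R(\delta_i)$ have type $(\omega,Q)$. So $V$ is an extension of $V_2$ by $V_1$, where $V_i=\R(\delta_i)\boxtimes_\omega\PP$, and the form puts $V_1$ and $V_2$ in duality. Recall that $B_A(\delta_1,\delta_2)$ is induced from the character $\delta_1\chi^{-1}\otimes\delta_2$ of the lower Borel subgroup. Proposition \ref{sheaf}(2), applied to the restriction of distributions to $\OO$, identifies $B_A(\delta_2,\delta_1)^*\otimes\omega$ with $D_1=\R^+(\delta_1)\boxtimes\PP\subset V_1$. We define $D_2\subset V_2$ symmetrically. The $D_i$ are free of rank one over $\D(H)$, so they are lattices by Lemma \ref{gen}. Each is the orthogonal of the other.

The Dirac masses span a dense submodule of $D_1$, and they grow under $\alpha$ at a bounded exponential rate. So $N\perp D_1$ if $\lambda_2$ is large. The closure $M$ of $N+D_1$ is then an isotropic lattice. It maps to $D_2$ with a cokernel finite over $A$. The fibres of this cokernel are dual, up to twist, to finite dimensional subrepresentations of the fibres of $B_A(\delta_1,\delta_2)$. Non-zero ones exist only where $\delta_1\delta_2^{-1}=\chi x^i$. So $M\to D_2$ is surjective. It follows that $M^\perp\cap V_1=D_1$, and $M^\perp$ maps into $D_2$. Hence $M=M^\perp$ is an extension of $D_2$ by $D_1$, and $V/M$ has the stated form.
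\end{proof}

\subsection{Exceptional points}
\begin{proof}[Proof of Theorem \ref{B}(2)]
Here $A$ is a field, which we may replace by a finite extension. Lattices are then locally free, so $M^{\perp\perp}=M$.

Suppose first that $\Delta$ is trianguline, with $(\delta_1\delta_2^{-1})^{\pm1}\ne\chi x^i$ for all $i\ge0$. Neither $D_1$ nor $D_2$ has a non-zero finite dimensional quotient. So the lattice $M=M^\perp$ just constructed contains no smaller lattice. By duality it lies in no larger one. It is therefore unique.

Suppose now that $\Delta$ is not trianguline over any finite extension. Then $\psi-X$ is surjective for every annulus. Otherwise, by Lemma \ref{surj}, its cokernel at some point would be finite dimensional and non-zero. By duality $\Delta$ would contain a common eigenvector of $\varphi$ and $\Gamma$. The divisor of this vector is $(\varphi,\Gamma)$-stable, so is that of a power of $t$, and dividing by this power gives a triangulation.

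We show that every lattice $M$ is isotropic. Let $v,v'\in M$ be as in Lemma \ref{growth}, and take the annulus $\Lambda^{-1}\le|X|\le\Lambda$ with $\Lambda\gg\mu$. We claim that the equation $(\alpha^{-1}-X)\mathbf u=v$ has a solution in $V_\B$. Choose $z$ with $(\psi-X)z=\Res_\OO v$. By \eqref{alpha} and \eqref{transp}, we need a certain element of $\Delta_\B$ to be orthogonal to $\Delta_\B^{\psi=X}$. This may be checked over the smaller annulus $|\pi|\Lambda\le|X|\le\Lambda$. There the condition is independent of the choice of $z$, by Proposition \ref{orth}. It holds because $-\sum_{k\ge0}X^{-k-1}\alpha^{-k}v$ is a solution there. This proves the claim.

Write $\mathbf u=\sum X^{-k}u_k$, so that $u_k=O(\Lambda^{-|k|})$. Then $v=\alpha^{-1}u_0-u_1$, and $\alpha^ku_0=u_{-k}$, $\alpha^{-k}u_1=u_{k+1}$ for $k\geq0$. By \eqref{pol}, both $\alpha^{-1}u_0$ and $u_1$ are orthogonal to $v'$. So $M$ is isotropic. Applying this to $M^\perp$ gives $M=M^\perp$ for every lattice. As any two lattices lie in a third, there is only one.
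\end{proof}

\subsection{The equivalence in rank two}
\begin{proof}[Proof of Theorem \ref{B}(3)]
Let $M$ be an isotropic lattice, so that $\langle M,M\rangle\subset\D(H)$. Its image in the fibre $V_y$ is a lattice. By uniqueness this image is its own orthogonal, so $\langle\ ,\ \rangle$ is perfect on it. Hence, for each point of $\widehat H$, there are $x_1,x_2,x_1',x_2'\in M$ such that $\delta=\det\langle x_i',x_j\rangle$ does not vanish at that point. For $x\in M$, Cramer's rule writes $\delta x$ as a $\D(H)$-combination of $x_1$ and $x_2$. This identity holds in the rank two module $V$, hence in $M$. So $M$ is locally free with a perfect pairing. That is, $M=M^\perp$, and its fibres are the lattices of the $V_y$.

If $M'\subset M$ is a lattice, then $M/M'$ is finite over $A$ with zero fibres, so $M'=M$. If $M'\supset M$, this gives $M'^\perp=M$, whence $M'\subset M^\perp=M$. Uniqueness follows. The base change of $M$ is again a lattice, which gives the compatibility with base change.
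\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Theorem \ref{B}(3) and Proposition \ref{ff}, a module $\Delta$ without exceptional points gives a polarized elliptic module of rank two.

Conversely, let $M$ be such a module, of type $(\omega,Q)$. By Theorem \ref{A}, it is a lattice for a unique $\Delta$ of rank two. A polarization identifies $M$ with the dual lattice in $\check V\otimes\omega$. By Proposition \ref{ff}, it comes from a unique perfect equivariant pairing $\Delta\times\Delta\to\R(\omega\chi)$. The sign in \eqref{pol} says that this pairing is alternating, so it is an isomorphism $\wedge^2\Delta\cong\R(\omega\chi)$. Then $Q$ differs from the Sen polynomial by a constant which kills $\Delta/t$, so the two are equal. By full faithfulness, isomorphisms on the two sides correspond.

Finally, each fibre $M_y$ is a lattice equal to its orthogonal. By duality, and since any two lattices lie in a third, $y$ is exceptional if and only if there is a lattice strictly containing $M_y$. This happens if and only if $\Pi_y=V_y/M_y$ has a non-zero finite dimensional subrepresentation.
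\end{proof}

\end{document}
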